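\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{assumption}{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\caA}{\mathcal A}
\newcommand{\caH}{\mathcal H}
\newcommand{\caR}{\mathcal R}
\newcommand{\caY}{\mathcal Y}
\newcommand{\frP}{\mathfrak P}
\newcommand{\bbC}{\mathbb C}
\newcommand{\bbR}{\mathbb R}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\e}{\mathrm e}
\newcommand{\dd}{\mathrm d}
\newcommand{\fn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\wn}[1]{\|#1\|_{\mathrm W}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}

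\begin{document}

\title[The global Markov property at all temperatures]{The global Markov property of quantum spin systems at all temperatures,\\ with applications to classical restrictions and entanglement}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the equilibrium states of a finite-range quantum spin system are approximate Markov fields in every dimension and at every positive temperature. If a layer $B$ of width $\ell$ separates two regions $A$ and $C$ of arbitrary size, then the conditional mutual information $I(A:C|B)$ is at most a constant times the surface area of $A$ times $\e^{-\ell/\xi}$, with $\xi$ growing linearly in the inverse temperature. This is the conjectured global Markov property. It holds for all KMS states and gives a local channel, common to all phases, that plays the role of the classical DLR kernel. We draw consequences for classical restrictions and for measurement-induced entanglement. The proof combines complex interpolation with a Lieb--Robinson bound in a factorization norm.
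\end{abstract}
\maketitle

\section{Introduction}

This paper is about the locality of conditioning in thermal states of quantum spin systems. In a classical Gibbs distribution with a finite-range potential, the spins in a region $A$ become independent of the exterior once the spins in a layer $B$ around $A$ are given. That is true at every temperature, in every phase and for $A$ of any size. De Roeck, Maes, Neto\v{c}n\'y and Sch\"utz \cite{DMNS} asked how much of this locality is present in a quantum equilibrium state. They condition by measuring a single-site observable $X$ everywhere, which produces a classical distribution $\mu^X$. They prove that $\mu^X$ is Gibbsian in two perturbative regimes, and they find a ground state for which $\mu^X$ is not quasi-local.

Here we leave the layer $B$ unmeasured. The dependence that remains between $A$ and the exterior $C$ is then quantified by the conditional mutual information
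\[
I(A:C|B)=S(AB)+S(BC)-S(B)-S(ABC),
\]
where $S$ is the von Neumann entropy. The \emph{global Markov property} is the statement that $I(A:C|B)$ decays exponentially in the width of $B$, with a prefactor at most polynomial in the size of the regions. It has been conjectured in several forms \cite{KB,K}, used as a hypothesis \cite{BK}, and left open in \cite{CR}. To our knowledge, for noncommuting interactions in dimension $d\ge2$ it was known only at high temperature. We prove three things, for all $d$ and all inverse temperatures $0<\beta<\infty$.

\begin{enumerate}
\item Finite-volume Gibbs states of a finite-range interaction satisfy
\begin{equation}\label{eq:intro}
I(A:C|B)\le \mathrm{const}\cdot\beta(1+\beta)\,\min\{|\partial A|,|\partial C|\}\;\e^{-\dist(A,C)/\xi}
\end{equation}
with $\xi=O(1+\beta)$, for every partition of the volume into $A,B,C$. See Theorem \ref{thm:main}. The surface factor is optimal, and so is the growth of $\xi$ up to a logarithm (Proposition \ref{prop:sharp}).
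\item The same estimate holds for every infinite-volume KMS state. A single channel acting on the layer rebuilds the region $A$ in all of these states, up to an exponentially small error. See Theorem \ref{thm:kms}.
\item For every observable $X$, the conditional probabilities of $\mu^X$ across such a layer are approximated by expectations of operators in the layer. Measurements outside the layer induce almost no squashed entanglement across it. See Corollary \ref{cor:meas}.
\end{enumerate}

We assume neither decay of correlations nor uniqueness of the equilibrium state. The proof has two steps. The first bounds $I(A:C|B)$ by the cost of writing the real-time evolution $\e^{-itH}$ as a sum of products of an operator on $AB$ with an operator on $BC$. The second shows that this cost is almost minimal as long as $C$ lies outside the light cone of $A$.

Section \ref{sec:ex} spells out the results for the quantum Ising model. Notation is fixed in Section \ref{sec:setup} and the theorems are stated in Section \ref{sec:results}. Section \ref{sec:disc} compares them with earlier work and explains why the usual Lieb--Robinson bound does not suffice. The two steps of the proof occupy Sections \ref{sec:interp} and \ref{sec:LR}, and Section \ref{sec:inf} treats infinite volume. The lower bound is proved in the Appendix.

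\section{Example: the quantum Ising model}\label{sec:ex}

Consider the Hamiltonian
\[
H=-J\sum_{\langle i,j\rangle}\sigma^x_i\sigma^x_j-h\sum_i\sigma^z_i
\]
on $\bbZ^d$. Let $A$ be a finite set with $|\partial A|$ boundary bonds, let $B$ consist of the sites outside $A$ at distance less than $\ell$ from $A$, and let $C$ be any finite set outside $A\cup B$. Our theorems give, in every equilibrium state,
\begin{equation}\label{eq:ising}
I(A:C|B)\le 77\,\beta|J|\,\xi\,|\partial A|\,\e^{-\ell/\xi},
\qquad \xi=1+\frac{\beta}{\pi}\bigl(8\e d|J|+2|h|\bigr).
\end{equation}

\begin{enumerate}
\item There is no condition on $J$, $h$ or $\beta<\infty$. For $d\ge2$ the bound covers the ordered phases, their mixtures and the thermal critical points.
\item If $A$ is a cube of side $L$, a layer of width of order $\log L$ screens it. The estimate of \cite{CR} becomes effective at a width of order $L^d$.
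\item The results on measurements hold for $X=\sigma^z$ as well as for $\sigma^x$ and $\sigma^y$. The low-temperature theorem of \cite{DMNS} excludes $\sigma^z$ and needs $|J|\ll|h|$. Its conclusion is of a different kind, since there the layer is measured too.
\end{enumerate}

\section{Set-up}\label{sec:setup}

Each site of $\bbZ^d$ carries the Hilbert space $\bbC^m$. For a finite set $Y\Subset\bbZ^d$ we write $\caH_Y$ for the tensor product and $\caA_Y$ for its matrix algebra. The quasi-local algebra is $\caA$. Distances are graph distances, and $AB$ stands for $A\cup B$.

\subsection{Quantum equilibrium states}

An interaction is a family of self-adjoint operators $\Phi(Y)\in\caA_Y$ indexed by the nonempty $Y\Subset\bbZ^d$. Its local Hamiltonians are $H_\Lambda=\sum_{Y\subset\Lambda}\Phi(Y)$.

The Weyl operators on $\bbC^m$ are the $m^2$ unitaries $|j\rangle\mapsto\e^{2\pi i bj/m}|j+a\rangle$, with $a,b\in\bbZ/m\bbZ$. For $m=2$ they are the identity and the Pauli matrices, up to a phase. A \emph{string} on $Y$ is a tensor product of Weyl operators over the sites of $Y$. Any two strings commute up to a phase, and the strings on $Y$ form an orthonormal basis of $\caA_Y$ for the normalized trace. For $h=\sum_Pc_PP\in\caA_Y$ we set $\wn{h}=\sum_P|c_P|$. This norm is invariant under conjugation by strings, and
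\[
\|h\|\le\wn h\le m^{|Y|}\|h\|
\]
by the Cauchy--Schwarz inequality. Put $J_Y=\wn{\Phi(Y)}$.

\begin{assumption}\label{ass}
There are $\alpha,v>0$ such that, for every site $i$,
\begin{equation}\label{eq:ass}
2\sum_{Y\ni i}|Y|\,\e^{\alpha\diam Y}J_Y\le\alpha v .
\end{equation}
\end{assumption}

Every bounded finite-range interaction satisfies this. So do the interactions of \cite{DMNS}, which are translation invariant and supported on connected sets, when $\|\Phi\|_\kappa=\sum_{Y\ni0}\e^{\kappa|Y|}\|\Phi(Y)\|$ is finite for some $\kappa>\log m$. The number $v$ is a Lieb--Robinson velocity. The \emph{surface weight} of a finite set $A\subset\Lambda$ is
\begin{equation}\label{eq:surface}
\Sigma_\Lambda(A)=\sum_{\substack{Y\subset\Lambda\\ Y\cap A\ne\emptyset,\ Y\not\subset A}}|Y|\,\e^{\alpha\diam Y}J_Y ,
\end{equation}
and $\Sigma(A)=\Sigma_{\bbZ^d}(A)$. Always $\Sigma_\Lambda(A)\le\Sigma(A)\le\alpha v|A|/2$. For an interaction of range $r$, $\Sigma_\Lambda(A)$ is at most $\alpha v/2$ times the number of sites of $A$ within distance $r$ of $\Lambda\setminus A$.

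In infinite volume, equilibrium states are the $\beta$-KMS states \cite{BR}. Whenever we speak of them we also assume that $\Phi$ is translation invariant with $\|\Phi\|_\kappa<\infty$ for some $\kappa>0$, so that the standard theory applies. The states themselves need not be translation invariant.

\subsection{Entropies}

We identify a state of a finite system with its density matrix and use natural logarithms. For a state $\sigma$ with marginals $\sigma_Y$, let $S(Y)_\sigma=-\Tr\sigma_Y\log\sigma_Y$ and
\[
S(A|B)_\sigma=S(AB)_\sigma-S(B)_\sigma,\qquad
I(A:C|B)_\sigma=S(A|B)_\sigma-S(A|BC)_\sigma .
\]
The relative entropy is $D(\sigma\|\rho)=\Tr\sigma(\log\sigma-\log\rho)$. By strong subadditivity \cite{LRu}, $I(A:C|B)$ is nonnegative and does not increase under channels on $A$ or on $C$, and $S(A|B)$ does not decrease under channels on $B$. The squashed entanglement $E_{\rm sq}(A:C)_\sigma$ is the infimum of $\frac12I(A:C|E)$ over all extensions of $\sigma_{AC}$ to a further system $E$ \cite{CW}.

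\subsection{Classical restriction}

We use the definitions of \cite{DMNS}. Let $X$ be a self-adjoint single-site matrix, and let $Q(x_V)\in\caA_V$ be the joint spectral projections of its copies in $V\Subset\bbZ^d$. The classical restriction of a state $\omega$, and the state conditioned on an outcome of positive probability, are
\[
\mu^X(x_V)=\omega\bigl(Q(x_V)\bigr),\qquad
\omega^{x_V}(\,\cdot\,)=\frac{\omega\bigl(Q(x_V)\,\cdot\,Q(x_V)\bigr)}{\mu^X(x_V)} .
\]

\section{Results}\label{sec:results}

Assumption \ref{ass} is in force throughout. For $0<\beta<\infty$ we set
\begin{equation}\label{eq:xi}
\xi=\frac1\alpha+\frac{\beta v}{\pi},\qquad
\delta(\ell)=14\,\alpha\xi\,\beta\,\e^{-\ell/\xi}.
\end{equation}

\begin{theorem}[Global Markov property]\label{thm:main}
Let $\Lambda\Subset\bbZ^d$ be the disjoint union of $A$, $B$ and $C$, with $A$ and $C$ nonempty, and let $\ell=\dist(A,C)$. Let $K_A\in\caA_A$ and $K_C\in\caA_C$ be arbitrary self-adjoint operators, and put
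\[
H=H_\Lambda+K_A+K_C,\qquad \rho=\frac{\e^{-\beta H}}{\Tr\e^{-\beta H}} .
\]
Then
\begin{equation}\label{eq:main}
I(A:C|B)_\rho\le\min\{\Sigma_\Lambda(A),\Sigma_\Lambda(C)\}\,\delta(\ell).
\end{equation}
More generally, every density matrix $\sigma$ on $\caH_\Lambda$ satisfies
\begin{equation}\label{eq:strong}
I(A:C|B)_\sigma\le D(\sigma\|\rho)+\min\{\Sigma_\Lambda(A),\Sigma_\Lambda(C)\}\,\delta(\ell).
\end{equation}
Both bounds remain true if $C$ is enlarged by a finite-dimensional auxiliary system on which only $K_C$ acts.
\end{theorem}

The proof uses only the metric of $\bbZ^d$, so the theorem holds as stated on any finite metric space, and in particular on any graph of bounded degree. Parts of $A$ and $C$ may be traced out, by strong subadditivity. Thus \eqref{eq:main} applies whenever $B$ contains a layer that separates the two regions. Without separation there is no decay in general, as the classical Ising model at low temperature shows.

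Inequality \eqref{eq:strong} says that any state has to pay for conditional dependence across $B$ with excess free energy. This form lets us reach all KMS states, whether or not they are limits of finite-volume Gibbs states.

\begin{theorem}[KMS states and their local kernel]\label{thm:kms}
Let $A,B\Subset\bbZ^d$ be disjoint with $A\neq\emptyset$, let $\ell=\dist(A,\bbZ^d\setminus AB)$, and put $\varepsilon=\Sigma(A)\,\delta(\ell)$.
\begin{enumerate}
\item[(a)] Every $\beta$-KMS state $\omega$ satisfies $I(A:C|B)_\omega\le\varepsilon$ for all finite $C\subset\bbZ^d\setminus AB$.
\item[(b)] There is a unital completely positive map $\gamma:\caA_{AB}\to\caA_B$, depending only on $\Phi$, $\beta$, $A$ and $B$, such that every $\beta$-KMS state $\omega$ satisfies
\begin{equation}\label{eq:dlr}
\|\omega\circ\gamma-\omega\|\le2\sqrt\varepsilon .
\end{equation}
Here $\gamma$ is extended to $\caA$ by tensoring with the identity outside $AB$.
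\end{enumerate}
\end{theorem}

The state $\omega\circ\gamma$ depends only on the restriction of $\omega$ to the complement of $A$. Hence \eqref{eq:dlr} is an approximate Dobrushin--Lanford--Ruelle (DLR) equation: one erases $A$ and draws it again from the surrounding layer, by a rule that does not depend on the phase.

\begin{corollary}[Classical restrictions and entanglement]\label{cor:meas}
Take $A$, $B$, $\varepsilon$ and $\gamma$ as in Theorem \ref{thm:kms}. Let $\omega$ be a $\beta$-KMS state, $C$ a finite set outside $AB$, and $X$ any single-site observable.
\begin{enumerate}
\item[(a)] The operators $M(x_A)=\gamma(Q(x_A))\in\caA_B$ are positive, sum to $1$, and satisfy
\[
\sum_{x_C}\mu^X(x_C)\sum_{x_A}\bigl|\mu^X(x_A|x_C)-\omega^{x_C}\bigl(M(x_A)\bigr)\bigr|\le2\sqrt\varepsilon .
\]
\item[(b)] For every $V\subset A\cup C$,
\[
\sum_{x_V}\mu^X(x_V)\,E_{\rm sq}(A\setminus V:C\setminus V)_{\omega^{x_V}}\le\varepsilon/2 .
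\]
In particular $E_{\rm sq}(A:C)_\omega\le\varepsilon/2$.
\end{enumerate}
\end{corollary}

The last result shows that little can be gained in \eqref{eq:intro}.

\begin{proposition}[Lower bound]\label{prop:sharp}
Let $m=2$ and let the only nonzero terms of the interaction be
\[
\Phi(\{i,i+e_1\})=-\tfrac12\bigl(\sigma^x_i\sigma^x_{i+e_1}+\sigma^y_i\sigma^y_{i+e_1}\bigr).
\]
Cut $\Lambda=\{1,\dots,6n\}\times\Lambda'$, with $\Lambda'\Subset\bbZ^{d-1}$, into three consecutive slabs $A,B,C$ of width $2n$. There are absolute constants $b,c>0$ such that the Gibbs state of $H_\Lambda$ has $I(A:C|B)\ge c\,|\Lambda'|$ whenever $\beta\ge bn$.
\end{proposition}

So the prefactor must grow at least like the surface area. If it is polynomial in $\beta$, the decay length must be at least of order $\beta/\log\beta$.

\section{Discussion}\label{sec:disc}

\subsection{Markov properties of quantum Gibbs states}

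The results we know of fall into the following groups.\\[1mm]
\emph{Commuting interactions:} the Markov property is exact \cite{LP,BP}.\\[1mm]
\emph{Dimension $d=1$:} Kato and Brand\~ao \cite{KB} proved stretched exponential decay, and Kuwahara \cite{K} exponential decay.\\[1mm]
\emph{High temperature:} global bounds were obtained by Bakshi, Liu, Moitra and Tang \cite{BLMT}; see also Kim, Yang and Lee \cite{KYL}.\\[1mm]
\emph{Under rapid mixing or uniform clustering:} Kato and Kuwahara \cite{KK} proved stretched exponential decay with a polynomial prefactor.\\[1mm]
\emph{All temperatures and dimensions:} Kuwahara \cite{K} proved decay with a prefactor that is exponential in the sizes of both $A$ and $C$. Chen and Rouz\'e \cite{CR} reduced the exponential dependence to $\min\{|A|,|C|\}$, which is called the local Markov property. Yang \cite{Y} has improved the local estimate. These are the works closest to ours.\\[1mm]
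Theorem \ref{thm:main} has a prefactor linear in the surface, with no restriction on the temperature. It applies to every subvolume, so it also establishes the uniform Markov condition that Brand\~ao and Kastoryano \cite{BK} assume for the preparation of thermal states.

The cluster expansion and transfer operator methods behind \cite{DMNS,NR,O} control the evolution in imaginary time. For $d\ge2$ that evolution can blow up \cite{Bo}, and the operator comparison between KMS states and finite-volume Gibbs states, known as weak Gibbsianness, can fail \cite{Pe,We}. Our proof uses locality in real time only, so these examples are no obstacle to it.

\subsection{Classical restrictions and measurement-induced entanglement}

Corollary \ref{cor:meas} does not say that $\mu^X$ is Gibbsian. For that, the operators $M(x_A)$ would have to be replaced by functions of the outcomes $x_B$, and the average by a uniform bound. The corollary does locate a source of nonlocality. On average over outcomes, any amount of measuring on the two sides of a corridor of logarithmic width creates almost no squashed entanglement across it. Measuring the corridor itself can create long-range entanglement at positive temperature, as in the three-dimensional cluster state \cite{RBH}.

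Kuwahara and Saito \cite{KS} proved exponential clustering at all temperatures for a measure of entanglement based on the partial transpose. Corollary \ref{cor:meas}(b) gives such clustering for the squashed entanglement, which vanishes only on separable states \cite{BCY}.

\subsection{The method}

It is known from Osborne \cite{Os} and from Haah, Hastings, Kothari and Low \cite{HHKL} that, outside the light cone, $\e^{-itH}$ is close in operator norm to a product of a unitary on $AB$ and a unitary on $BC$. We need control in a much larger norm, which is a projective relative of the Haagerup tensor norm \cite{Pi}. The integral inequality that we iterate has the form familiar from \cite{LR,HK,NS}. The new point is that it closes in this larger norm, once one takes a supremum over a suitable class of time-dependent Hamiltonians.

Deriving entropy inequalities by interpolating in a strip and differentiating at its edge is a technique of \cite{Wi,JRSWW,SBT}. The analytic family in Section \ref{sec:interp} is, as far as we know, new. Its use of the marginals of a purification is similar in spirit to \cite{LKH}.

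\subsubsection{Example}

Approximate factorization in operator norm does not by itself imply a Markov property. The following example uses nearly orthogonal vectors, as in quantum fingerprinting \cite{BCWW}. Let $q$ be prime, $\caH_B=\bbC^q$ and $\caH_A=\caH_C=\bbC^{q^2}$. Take $q$ mutually unbiased bases of $\bbC^q$. They consist of $q^2$ unit vectors $\varphi_a$ with overlaps of modulus at most $q^{-1/2}$. Let $p_a$ project on $\varphi_a$, let $\lambda=10\log q$, and put $H=H_1+H_2$ with
\[
H_1=-\lambda\sum_a|a\rangle\langle a|\otimes p_a\otimes1,\qquad
H_2=-\lambda\sum_a1\otimes p_a\otimes|a\rangle\langle a| .
\]
Then $\|[H_1,H_2]\|\le\lambda^2q^{-1/2}$, so that $\|\e^{-itH}-\e^{-itH_1}\e^{-itH_2}\|\le t^2\lambda^2q^{-1/2}$. The $q^2$ vectors $|a\rangle\otimes\varphi_a\otimes|a\rangle$ have energy $-2\lambda$, and all other eigenvalues are at least $-\lambda(1+q^{-1/2})$. At $\beta=1$ the Gibbs state is therefore within $O(q^{-6})$, in trace norm, of the uniform mixture of these vectors. By continuity of the entropy, $I(A:C|B)=\log q+o(1)$ as $q\to\infty$.

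\section{Reduction to real time}\label{sec:interp}

In this section $\caH_A$, $\caH_B$ and $\caH_C$ are arbitrary finite-dimensional Hilbert spaces.

\subsection{The factorization norm}

For $M\in\caA_{ABC}$ define
\begin{equation}\label{eq:norm}
\fn M=\inf\Bigl\{\sum_k\|F_k\|\,\|G_k\|\ :\ M=\sum_kF_kG_k,\ \ F_k\in\caA_{AB},\ G_k\in\caA_{BC}\Bigr\},
\end{equation}
where the sums are finite. This is a norm and $\fn M\ge\|M\|$. The order of the two factors matters. We shall often use that
\begin{equation}\label{eq:inv}
\fn{uM}=\fn M=\fn{Mu'}
\end{equation}
for unitaries $u$ in $\caA_{AB}$ or in $\caA_C$, and $u'$ in $\caA_{BC}$ or in $\caA_A$. Indeed, each of these can be absorbed in $F_k$ or in $G_k$. For instance $uF_kG_k=F_k(uG_k)$ if $u\in\caA_C$. It follows that a product unitary $u_A\otimes u_B\otimes u_C$ acts isometrically from either side.

\begin{proposition}\label{prop:interp}
Let $H=H_1+H_2$ with $H_1\in\caA_{AB}$ and $H_2\in\caA_{BC}$ self-adjoint, and let $\rho=\e^{-\beta H}/\Tr\e^{-\beta H}$. Then every density matrix $\sigma$ satisfies
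\begin{equation}\label{eq:interp}
I(A:C|B)_\sigma\le D(\sigma\|\rho)+\frac\pi\beta\int_\bbR\frac{\log\fn{\e^{-itH}}}{\sinh^2(\pi t/\beta)}\,\dd t .
\end{equation}
\end{proposition}

If $H_1$ and $H_2$ commute, the integrand vanishes and the exact Markov property of $\rho$ is recovered.

\subsection{An analytic family of functionals}

Let $\psi\in\caH_{ABC}\otimes\caH_R$ be a purification of $\sigma$, with $\caH_R$ finite-dimensional. We write $\sigma_Y$ for the marginals of $\psi$. Powers and logarithms of $\sigma_Y$ are taken on its support and set to zero on its kernel. Thus $\sigma_Y^z$ is entire in $z$, and $\sigma_Y^0$ is the support projection, which fixes $\psi$. Put
\begin{equation}\label{eq:T}
T(z)=\sigma_{CR}^{-z}\;\sigma_{ACR}^{z}\;\sigma_{AR}^{-z},
\end{equation}
and define a linear functional $L_z$ on $\caA_{ABC}$ by
\[
L_z(a\otimes b\otimes c)=\langle\psi,\,a\,b\,T(z)\,c\,\psi\rangle,\qquad a\in\caA_A,\ b\in\caA_B,\ c\in\caA_C .
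\]
The right-hand side is trilinear, so $L_z$ is well defined. Since $T(z)$ commutes with $\caA_B$,
\begin{equation}\label{eq:LFG}
L_z(FG)=\langle\psi,\,F\,T(z)\,G\,\psi\rangle\qquad\text{for }F\in\caA_{AB},\ G\in\caA_{BC}.
\end{equation}

\begin{lemma}\label{lem:L}
For every $M\in\caA_{ABC}$,
\[
|L_z(M)|\le\fn M\quad\text{if }\re z=0,\qquad
|L_z(M)|\le(\Tr M^*M)^{1/2}\quad\text{if }\re z=\tfrac12 .
\]
\end{lemma}

\begin{proof}
If $\re z=0$ then $\|T(z)\|\le1$, and the first bound follows from \eqref{eq:LFG}.

Let $\re z=\frac12$ and put $\psi_1=\sigma_{CR}^{-\bar z}\psi$ and $\psi_2=\sigma_{AR}^{-z}\psi$. The operator $\sigma_{CR}$ commutes with $a$ and $b$, the operator $\sigma_{AR}$ commutes with $b$ and $c$, and $\sigma_{ACR}$ commutes with $b$. Hence
\begin{equation}\label{eq:L12}
L_z(a\otimes b\otimes c)=\langle a^*\psi_1,\;\sigma_{ACR}^z\,b\,c\,\psi_2\rangle .
\end{equation}
Choose orthonormal bases $|i\rangle$, $|j\rangle$, $|k\rangle$ of $\caH_A$, $\caH_B$, $\caH_C$ and expand
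\[
\psi_1=\sum_{i,j}|i\rangle\otimes|j\rangle\otimes\chi_{ij},\qquad
\psi_2=\sum_{j,k}|j\rangle\otimes|k\rangle\otimes\eta_{jk},
\]
with $\chi_{ij}\in\caH_{CR}$ and $\eta_{jk}\in\caH_{AR}$. Because $z+\bar z=1$,
\begin{equation}\label{eq:bessel}
\begin{split}
\sum_{i,j}|\chi_{ij}\rangle\langle\chi_{ij}|&=\sigma_{CR}^{-\bar z}\,\sigma_{CR}\,\sigma_{CR}^{-z}\le1,\\
\sum_{j,k}|\eta_{jk}\rangle\langle\eta_{jk}|&=\sigma_{AR}^{-z}\,\sigma_{AR}\,\sigma_{AR}^{-\bar z}\le1 .
\end{split}
\end{equation}
For the matrix unit $E=|i\rangle\langle i'|\otimes|j\rangle\langle j'|\otimes|k\rangle\langle k'|$, formula \eqref{eq:L12} becomes an inner product in $\caH_{ACR}$:
\[
L_z(E)=\bigl\langle\,|i'\rangle\otimes\chi_{ij}\,,\ \sigma_{ACR}^z\bigl(|k\rangle\otimes\eta_{j'k'}\bigr)\bigr\rangle .
\]
The left vector is indexed by $(i',i,j)$ and the right vector by $(k,j',k')$. By \eqref{eq:bessel}, the rank-one operators of each of these two families sum to at most the identity on $\caH_{ACR}$. Summing over all six indices therefore gives
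\[
\sum_E|L_z(E)|^2\le\Tr\bigl[(\sigma_{ACR}^z)^*\sigma_{ACR}^z\bigr]=\Tr\sigma_{ACR}=1 .
\]
Expand $M$ in matrix units and apply the Cauchy--Schwarz inequality.
\end{proof}

\subsection{Interpolation -- proof of Proposition \ref{prop:interp}}

Consider
\[
f(z)=L_z(\rho^z).
\]
This is a finite linear combination of functions $\e^{\lambda z}$ with real $\lambda$, so it is entire and bounded on vertical strips. Write $n(t)=\log\fn{\e^{-itH}}\ge0$. By Lemma \ref{lem:L}, for real $y$,
\begin{equation}\label{eq:bdry}
\log|f(iy)|\le n(\beta y),\qquad |f(\tfrac12+iy)|\le(\Tr\rho)^{1/2}=1 .
\end{equation}

We compute $f$ to first order at $z=0$. The three support projections in $T(0)$ fix $\psi$. Hence $f(0)=1$, and by \eqref{eq:LFG} the functional $L_0$ agrees with $\sigma$ on $\caA_{AB}$ and on $\caA_{BC}$. Since $\log\rho\in\caA_{AB}+\caA_{BC}$, we get $L_0(\log\rho)=\Tr\sigma\log\rho$. For the same reason,
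\begin{align*}
\langle\psi,T'(0)\psi\rangle
&=\bigl\langle\psi,(-\log\sigma_{CR}+\log\sigma_{ACR}-\log\sigma_{AR})\psi\bigr\rangle\\
&=S(CR)-S(ACR)+S(AR)=S(AB)_\sigma-S(B)_\sigma+S(BC)_\sigma ,
\end{align*}
where the last step uses that $\psi$ is pure. Adding the two contributions,
\begin{equation}\label{eq:fprime}
f'(0)=I(A:C|B)_\sigma-D(\sigma\|\rho).
\end{equation}

We use Hirschman's form of the three-lines theorem \cite{Hi}. If $g$ is bounded and continuous on $0\le\re w\le1$ and holomorphic inside, then for $0<\theta<1$
\[
\log|g(\theta)|\le\frac{\sin\pi\theta}{2}\int_\bbR\Bigl[\frac{\log|g(iu)|}{\cosh\pi u-\cos\pi\theta}+\frac{\log|g(1+iu)|}{\cosh\pi u+\cos\pi\theta}\Bigr]\dd u .
\]
Take $g(w)=f(w/2)$. From \eqref{eq:bdry}, together with $n\ge0$, $\sin\pi\theta\le\pi\theta$ and $\cos\pi\theta\le1$, we obtain
\[
\frac2\theta\log|f(\theta/2)|\le\pi\int_\bbR\frac{n(\beta u/2)}{\cosh\pi u-1}\,\dd u
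=\frac\pi\beta\int_\bbR\frac{n(t)}{\sinh^2(\pi t/\beta)}\,\dd t .
\]
As $\theta\downarrow0$, the left-hand side tends to the real number \eqref{eq:fprime}. \qed

\section{A Lieb--Robinson bound for the factorization norm}\label{sec:LR}

We return to the setting of Theorem \ref{thm:main}. An auxiliary system, if present, is counted as part of $\caH_C$. Abbreviate $\Sigma=\min\{\Sigma_\Lambda(A),\Sigma_\Lambda(C)\}$.

\begin{proposition}\label{prop:LR}
Suppose that $\Phi(Y)=0$ whenever $Y$ meets both $A$ and $C$. Then, for all real $t$,
\begin{equation}\label{eq:LR}
\log\fn{\e^{-itH}}\le\Sigma\,|t|\,\min\bigl\{1,\ \e^{-\alpha\ell}\bigl(\e^{\alpha v|t|}-1\bigr)\bigr\}.
\end{equation}
\end{proposition}

The hypotheses are unchanged when $H$ is replaced by $-H$, so we fix $t>0$. The terms $\Phi(Y)$ with $Y\subset A$ or $Y\subset C$ are absorbed in $K_A$ and $K_C$. The other relevant sets $Y\subset\Lambda$ fall into three families:
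\begin{itemize}
\item $\caY_A$, the subsets of $AB$ that meet both $A$ and $B$;
\item $\caY_B$, the nonempty subsets of $B$;
\item $\caY_C$, the subsets of $BC$ that meet both $B$ and $C$.
\end{itemize}

\subsection{Time-dependent Hamiltonians}

A \emph{protocol} is a function on $[0,t]$ of the form
\[
H(s)=K_A(s)+K_C(s)+\sum_{Y\in\caY_A\cup\caY_B\cup\caY_C}h_Y(s),
\]
given together with this decomposition. All terms are self-adjoint and piecewise constant in $s$. The operators $K_A(s)\in\caA_A$ and $K_C(s)\in\caA_C$ are arbitrary, while
\[
h_Y(s)\in\caA_Y,\qquad \wn{h_Y(s)}\le J_Y .
\]
Let $U(s',s)$ be its propagator, so that $\partial_{s'}U(s',s)=-iH(s')U(s',s)$ and $U(s,s)=1$. We split $H(s)=H^0(s)+V(s)$, where
\[
V(s)=K_A(s)+\sum_{Y\in\caY_A}h_Y(s),\qquad H^0(s)\in\caA_{BC}.
\]
Let $U^0(s)\in\caA_{BC}$ be the propagator of $H^0$ from time $0$ to time $s$, and set
\[
W(s)=U(s,0)\,U^0(s)^* .
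\]

For $0\le r\le t$, let $\frP_r$ be the class of protocols in which $C$ is uncoupled until time $r$, meaning that $h_Y(s)=0$ for $Y\in\caY_C$ and $s<r$. For such a protocol and $s\le r$, the evolution generated by $K_C$ cancels in $W(s)$, so
\begin{equation}\label{eq:WAB}
W(s)\in\caA_{AB}.
\end{equation}
Define
\[
N(r)=\sup_{H(\cdot)\in\frP_r}\fn{U(t,0)} .
\]
This is finite because all norms on $\caA_{ABC}$ are equivalent, and it is nonincreasing in $r$. Our aim is to bound $N(0)$.

The class $\frP_r$ is stable under two operations. One may splice two of its members at any time. One may also conjugate a member by a string during any time interval, since this preserves supports and the norm $\wn{\cdot}$. The second operation shows that inserting a string $P$ costs nothing:
\begin{equation}\label{eq:insert}
\fn{U(t,s)\,P\,W(s)}\le N(r)\qquad\text{for }H(\cdot)\in\frP_r,\ 0\le s\le t .
\end{equation}
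Indeed, $U(t,s)PW(s)=P\,\hat U(t,0)\,U^0(s)^*$, where $\hat U$ belongs to the protocol equal to $H$ before time $s$ and to $P^*HP$ afterwards. The two outer factors act isometrically by \eqref{eq:inv}.

We need one identity. For two protocols $H$ and $\tilde H$, put
\begin{equation}\label{eq:E}
E(s)=U(t,s)\,\tilde W(s)\,U^0(s),\qquad\text{so that}\quad E(0)=U(t,0).
\end{equation}
A tilde marks the objects that belong to $\tilde H$. We have $\partial_sU(t,s)=iU(t,s)H$, $\partial_s\tilde W=-i\tilde H\tilde W+i\tilde W\tilde H^0$ and $\partial_sU^0=-iH^0U^0$. Hence, except at finitely many times,
\begin{equation}\label{eq:duhamel}
E'(s)=i\,U(t,s)\Bigl(\bigl[H^0-\tilde H^0,\tilde W\bigr]+(V-\tilde V)\,\tilde W\Bigr)U^0(s),
\end{equation}
with everything in the bracket evaluated at time $s$. The operator $U(t,s)$ depends only on times after $s$, and $\tilde W(s)$ only on times before $s$. They are therefore the operators $U(t,s)$ and $W(s)$ of a single protocol, which equals $\tilde H$ before $s$ and $H$ afterwards. We call it the protocol \emph{spliced at $s$}.

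\subsection{The commutator estimate}

\begin{lemma}\label{lem:comm}
Let $0\le s\le r\le t$, let $H(\cdot)\in\frP_r$, and let $P$ be a string on a set $Z\subset B$. Then
\[
\fn{U(t,s)\,[P,W(s)]}\le N(r)\sum_{n\ge1}\frac{(2s)^n}{n!}\sum_{Y_1,\dots,Y_n}J_{Y_1}\cdots J_{Y_n}.
\]
The inner sum runs over $Y_1,\dots,Y_{n-1}\in\caY_B$ and $Y_n\in\caY_A$ such that consecutive members of the sequence $Z,Y_1,\dots,Y_n$ intersect.
\end{lemma}

\begin{proof}
Fix $r$. For $Z\subset B$ and $s\le r$, let $\phi_Z(s)$ be the supremum of $\fn{U(t,s)[P,W(s)]}$ over all protocols in $\frP_r$ and all strings $P$ on $Z$. As a supremum of continuous functions, $\phi_Z$ is measurable. By \eqref{eq:insert} and \eqref{eq:inv}, $\phi_Z\le2N(r)$.

Take $H(\cdot)\in\frP_r$ and a string $P$ on $Z$, and use \eqref{eq:E} with $\tilde H=PHP^*\in\frP_r$. Then $\tilde W=PWP^*$. Since $E(0)=U(t,s)W(s)U^0(s)$,
\[
E(s)-E(0)=U(t,s)\,[P,W(s)]\,P^*U^0(s).
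\]
The unitary $P^*U^0(s)$ lies in $\caA_{BC}$, so
\begin{equation}\label{eq:intE}
\fn{U(t,s)[P,W(s)]}\le\int_0^s\fn{E'(u)}\,\dd u .
\end{equation}
At times $u<r$ the terms in $\caY_C$ are absent. The string $P$ commutes with $K_A$, with $K_C$, and with every $h_Y$ such that $Y\cap Z=\emptyset$. With $\Delta_Y=h_Y-Ph_YP^*$ we thus have
\[
H^0-\tilde H^0=\sum_{Y\in\caY_B,\ Y\cap Z\ne\emptyset}\Delta_Y,\qquad
V-\tilde V=\sum_{Y\in\caY_A,\ Y\cap Z\ne\emptyset}\Delta_Y .
\]
Here $\Delta_Y\in\caA_Y$ and $\wn{\Delta_Y}\le2J_Y$. Insert this in \eqref{eq:duhamel} and expand each $\Delta_Y$ in strings $P'$ on $Y$. The protocol spliced at $u$ lies in $\frP_r$. Therefore $\fn{U(t,u)[P',\tilde W(u)]}\le\phi_Y(u)$ for $Y\in\caY_B$, and $\fn{U(t,u)P'\tilde W(u)}\le N(r)$ by \eqref{eq:insert}. Taking the supremum in \eqref{eq:intE} gives
\[
\phi_Z(s)\le2sN(r)\sum_{\substack{Y\in\caY_A\\ Y\cap Z\ne\emptyset}}J_Y
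+2\sum_{\substack{Y\in\caY_B\\ Y\cap Z\ne\emptyset}}J_Y\int_0^s\phi_Y(u)\,\dd u .
\]
Iterating this inequality produces the stated series. The remainder after $n$ steps is at most $2N(r)\bigl(2s\sum_{Y\subset B}J_Y\bigr)^n/n!$, which tends to zero.
\end{proof}

\subsection{Closing the estimate -- proof of Proposition \ref{prop:LR}}

Take $H(\cdot)\in\frP_r$, and let $\tilde H\in\frP_t$ be obtained from it by deleting the terms in $\caY_C$ at all times. By \eqref{eq:WAB}, $\tilde W(s)\in\caA_{AB}$ for all $s$. Thus $E(t)=\tilde W(t)U^0(t)$ is a unitary on $AB$ times a unitary on $BC$, and $\fn{E(t)}=1$.

In \eqref{eq:duhamel} we now have $V=\tilde V$, so
\[
E'(s)=i\sum_{Y\in\caY_C}U(t,s)\,[h_Y(s),\tilde W(s)]\,U^0(s).
\]
This vanishes for $s<r$. For $s>r$, expand $h_Y(s)$ in strings and write each of them as $P_BP_C$, with $P_B$ on $Y\cap B$ and $P_C$ on $Y\cap C$. Then $[P_BP_C,\tilde W]=[P_B,\tilde W]P_C$, and the unitary $P_CU^0(s)\in\caA_{BC}$ does not change the norm. The protocol spliced at $s$ lies in $\frP_s$. Lemma \ref{lem:comm}, applied with $s$ in place of $r$, gives
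\[
\fn{E'(s)}\le G(s)\,N(s),\qquad
G(s)=\sum_{n\ge1}\frac{(2s)^n}{n!}\,w_n .
\]
Here $w_n=\sum J_{Y_0}\cdots J_{Y_n}$, summed over all chains with $Y_0\in\caY_C$, $Y_1,\dots,Y_{n-1}\in\caY_B$ and $Y_n\in\caY_A$ in which consecutive sets intersect. Since $E(0)=U(t,0)$, we conclude that
\[
N(r)\le1+\int_r^tG(s)N(s)\,\dd s\qquad(0\le r\le t).
\]
The function $N$ is bounded and monotone, so Gr\"onwall's lemma applies:
\begin{equation}\label{eq:gronwall}
\log\fn{\e^{-itH}}\le\log N(0)\le\int_0^tG(s)\,\dd s\le t\,G(t).
\end{equation}

It remains to count chains. Each one joins $C$ to $A$, so $\sum_k\diam Y_k\ge\ell$. With $\hat J_Y=\e^{\alpha\diam Y}J_Y$ this gives $w_n\le\e^{-\alpha\ell}\sum\hat J_{Y_0}\cdots\hat J_{Y_n}$. By \eqref{eq:ass},
\[
\sum_{Y':\,Y'\cap Y\ne\emptyset}|Y'|\,\hat J_{Y'}\le\frac{\alpha v}{2}\,|Y| .
\]
Summing successively over $Y_n,\dots,Y_1$ leaves $\sum_{Y_0\in\caY_C}|Y_0|\hat J_{Y_0}\le\Sigma_\Lambda(C)$. Summing from the other end leaves at most $\Sigma_\Lambda(A)$. Hence
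\[
w_n\le\Sigma\,\e^{-\alpha\ell}(\alpha v/2)^n,\qquad
G(t)\le\Sigma\,\e^{-\alpha\ell}\bigl(\e^{\alpha vt}-1\bigr).
\]
With \eqref{eq:gronwall} this is the second bound in \eqref{eq:LR}.

For the first bound, write the Dyson series of $\e^{-itH}$ in the perturbation $\sum_{Y\in\caY_C}\Phi(Y)$ and expand that perturbation in strings. Every resulting operator is a unitary on $AB$ tensored with a unitary on $C$. Therefore
\[
\fn{\e^{-itH}}\le\exp\Bigl(t\sum_{Y\in\caY_C}J_Y\Bigr)\le\e^{t\Sigma_\Lambda(C)} .
\]
The same argument with $\caY_A$ gives $\e^{t\Sigma_\Lambda(A)}$. \qed

\subsection{Proof of Theorem \ref{thm:main}}

It suffices to prove \eqref{eq:strong}. Suppose first that no term of $\Phi$ meets both $A$ and $C$, so that Propositions \ref{prop:interp} and \ref{prop:LR} both apply. Put $a=\alpha v\beta/\pi$ and substitute $x=\pi t/\beta$. For any $\theta\in(0,1]$ we have $\min\{1,y\}\le y^\theta$, and so
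\begin{equation}\label{eq:theta}
I(A:C|B)_\sigma-D(\sigma\|\rho)\le\frac{2\beta\Sigma}{\pi}\,\e^{-\theta\alpha\ell}\int_0^\infty\frac{x\,(\e^{ax}-1)^\theta}{\sinh^2x}\,\dd x .
\end{equation}
Choose $\theta=1/(1+a)=1/(\alpha\xi)$. Then $a\theta\le1$ and $a^\theta\le\e^{1/\e}<\frac32$, whence
\[
(\e^{ax}-1)^\theta\le(ax\,\e^{ax})^\theta\le\tfrac32\,x^\theta\e^x .
\]
Using $\sinh x\ge x$ on $(0,1]$ and $\sinh x\ge\frac12(1-\e^{-2})\e^x$ on $[1,\infty)$,
\[
\int_0^\infty\frac{x^{1+\theta}\e^x}{\sinh^2x}\,\dd x
\le\frac\e\theta+\frac{4}{(1-\e^{-2})^2}\int_1^\infty x^2\e^{-x}\,\dd x
\le\frac{\e+10}{\theta}.
\]
Since $\frac3\pi(\e+10)<13$, the right-hand side of \eqref{eq:theta} is at most $13\,\alpha\xi\beta\,\Sigma\,\e^{-\ell/\xi}$.

In general, let $H^\times$ be the sum of the terms $\Phi(Y)$, $Y\subset\Lambda$, that meet both $A$ and $C$. These sets have $|Y|\ge2$ and $\diam Y\ge\ell$, and they contribute to both surface weights. Hence $2\|H^\times\|\le\Sigma\,\e^{-\alpha\ell}$. The Gibbs state $\rho'$ of $H-H^\times$ is covered by the case just treated. Both $\beta\Tr\sigma H$ and $\log\Tr\e^{-\beta H}$ change by at most $\beta\|H^\times\|$ when $H^\times$ is removed, so
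\[
D(\sigma\|\rho')\le D(\sigma\|\rho)+\beta\Sigma\,\e^{-\alpha\ell}.
\]
As $\alpha\xi\ge1$, this raises the constant from $13$ to at most $14$. \qed

\begin{remark}
The integral in \eqref{eq:theta} converges whenever $a\theta<2$. So the theorem holds, with another prefactor, for every decay length larger than $\max\{1/\alpha,\ \beta v/2\pi\}$. For comparison, the nonrigorous entropy formula of conformal field theory \cite{CC} gives the decay length $\beta v/2\pi$ for a critical chain with sound velocity $v$.
\end{remark}

\section{Infinite volume}\label{sec:inf}

Let $A$, $B$ and $\varepsilon$ be as in Theorem \ref{thm:kms}. Put $\Gamma=AB$ and $h=\sum_{Y\cap\Gamma\ne\emptyset}\Phi(Y)$, a norm convergent sum. We quote two published results.

\smallskip\noindent
\emph{Local thermodynamic stability} (Araki and Sewell \cite{AS}). For a state $\sigma$ on $\caA$ let
\[
\Psi(\sigma)=\inf_{C\Subset\bbZ^d\setminus\Gamma}S(\Gamma|C)_\sigma-\beta\,\sigma(h).
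\]
If $\omega$ is a $\beta$-KMS state and $\sigma$ agrees with $\omega$ outside $\Gamma$, then $\Psi(\sigma)\le\Psi(\omega)$. By strong subadditivity, the infimum is the limit along any increasing sequence that exhausts $\bbZ^d\setminus\Gamma$.

\smallskip\noindent
\emph{Recovery} (Fawzi and Renner \cite{FR}). For every state $\sigma$ of a finite-dimensional system $ABC'$ there is a channel $\caR$ from $B$ to $AB$ such that the fidelity $\|\sigma^{1/2}\caR(\sigma_{BC'})^{1/2}\|_1$ is at least $\e^{-I(A:C'|B)_\sigma/2}$. In trace norm this implies
\begin{equation}\label{eq:FR}
\|\sigma-\caR(\sigma_{BC'})\|_1\le2\sqrt{I(A:C'|B)_\sigma}.
\end{equation}

\subsection{Mixtures of KMS states with a label}

To find one kernel for all phases, we let the exterior hold a record of the phase.

\begin{lemma}\label{lem:flag}
Let $\omega_1,\dots,\omega_k$ be $\beta$-KMS states, let $p$ be a probability vector, and let $E$ be an auxiliary system with Hilbert space $\bbC^k$. Then $\hat\omega=\sum_jp_j\,\omega_j\otimes|j\rangle\langle j|$ satisfies $I(A:CE|B)_{\hat\omega}\le\varepsilon$ for every finite $C\subset\bbZ^d\setminus\Gamma$.
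\end{lemma}

\begin{proof}
Extend $\Psi$ to states that include $E$ by conditioning on $CE$ instead of $C$. We first check that
\begin{equation}\label{eq:ltsflag}
\Psi(\sigma)\le\Psi(\hat\omega)\quad\text{if $\sigma$ agrees with $\hat\omega$ on $(\bbZ^d\setminus\Gamma)\cup E$.}
\end{equation}
Dephasing $E$ in the basis $|j\rangle$ does not decrease $\Psi(\sigma)$. It turns $\sigma$ into $\sum_jp_j\,\sigma_j\otimes|j\rangle\langle j|$, where $\sigma_j$ agrees with $\omega_j$ outside $\Gamma$. On this state $\Psi$ equals $\sum_jp_j\Psi(\sigma_j)$, which is at most $\sum_jp_j\Psi(\omega_j)=\Psi(\hat\omega)$.

Let $C_n$ be finite sets increasing to $\bbZ^d\setminus\Gamma$. Let $h_n$ be the part of $h$ with $Y\subset\Gamma C_n$, so that $\|h_n-h\|\to0$. For self-adjoint $K$ on $C_nE$, apply \eqref{eq:strong} to the restriction of $\hat\omega$, in the volume $\Gamma C_n$ with auxiliary system $E$, and with $K_A=0$ and $K_C=\beta^{-1}K-H_{C_n}$. The result is
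\[
I(A:C_nE|B)_{\hat\omega}+S(\Gamma C_nE)_{\hat\omega}-\beta\hat\omega(h_n)
\le\varepsilon+\hat\omega(K)+\log\Tr\e^{-\beta h_n-K}.
\]
By the Gibbs variational principle, the right-hand side equals
\[
\varepsilon+\max_\sigma\bigl\{S(\Gamma C_nE)_\sigma-\beta\sigma(h_n)+\hat\omega(K)-\sigma(K)\bigr\}.
\]
The expression in braces is affine in $K$, and it is concave and continuous in $\sigma$, which ranges over a compact convex set. By the minimax theorem, the infimum over $K$ may be taken inside the maximum. There it forces $\sigma$ to agree with $\hat\omega$ on $C_nE$. Let $\sigma_n$ be a maximizer under this constraint. Subtracting the common entropy of $C_nE$ gives
\begin{equation}\label{eq:n}
I(A:C_nE|B)_{\hat\omega}+S(\Gamma|C_nE)_{\hat\omega}-\beta\hat\omega(h_n)
\le\varepsilon+S(\Gamma|C_nE)_{\sigma_n}-\beta\sigma_n(h_n).
\end{equation}

Extend each $\sigma_n$ arbitrarily to the infinite system, and pass to a subsequence with a weak$^*$ limit $\sigma$. Then $\sigma$ agrees with $\hat\omega$ on $(\bbZ^d\setminus\Gamma)\cup E$. For $n'\le n$, strong subadditivity gives $S(\Gamma|C_nE)_{\sigma_n}\le S(\Gamma|C_{n'}E)_{\sigma_n}$. Insert this in \eqref{eq:n}, let $n\to\infty$ and then $n'\to\infty$:
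\[
\lim_nI(A:C_nE|B)_{\hat\omega}+\Psi(\hat\omega)\le\varepsilon+\Psi(\sigma).
\]
The number $\Psi(\hat\omega)$ is finite, since $|S(\Gamma|\,\cdot\,)|\le|\Gamma|\log m$. By \eqref{eq:ltsflag} the limit is at most $\varepsilon$. The lemma follows because $I(A:CE|B)$ increases with $C$.
\end{proof}

\subsection{The local kernel -- proof of Theorem \ref{thm:kms}}

Part (a) is the case $k=1$ of Lemma \ref{lem:flag}. For part (b), let $\caR$ range over the compact convex set of channels from $B$ to $AB$, and put
\[
\Delta(\caR;\omega,C)=\|\omega_{ABC}-\caR(\omega_{BC})\|_1 .
\]
This is convex and continuous in $\caR$, and nondecreasing in $C$. Fix a finite $C$ and KMS states $\omega_1,\dots,\omega_k$. By Lemma \ref{lem:flag} and \eqref{eq:FR}, for every probability vector $p$ there is a channel with
\[
\sum_jp_j\,\Delta(\caR;\omega_j,C)=\|\hat\omega_{ABCE}-\caR(\hat\omega_{BCE})\|_1\le2\sqrt\varepsilon .
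\]
By the minimax theorem, one channel satisfies $\Delta(\caR;\omega_j,C)\le2\sqrt\varepsilon$ for all $j$. The closed sets $\{\caR:\Delta(\caR;\omega,C)\le2\sqrt\varepsilon\}$, indexed by KMS states $\omega$ and finite sets $C$, thus have the finite intersection property. By compactness they have a common element. Its adjoint $\gamma$ satisfies \eqref{eq:dlr} on local observables, and by density on all of $\caA$. \qed

\subsection{Proof of Corollary \ref{cor:meas}}

The operators $M(x_A)$ are positive and sum to $1$ because $\gamma$ is positive and unital. The sum in (a) equals
\[
\sum_{x_A,x_C}\bigl|(\omega-\omega\circ\gamma)\bigl(Q(x_A)Q(x_C)\bigr)\bigr| .
\]
This is the value of $\omega-\omega\circ\gamma$ on an operator $\sum\pm Q(x_A)Q(x_C)$ of norm one, so \eqref{eq:dlr} applies.

For (b), put $A'=A\setminus V$ and $C'=C\setminus V$, and let $x_1$ and $x_2$ be classical registers holding the outcomes in $V\cap A$ and $V\cap C$. Using $B$ as the extending system, twice the sum in (b) is at most
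\[
I(A':C'|Bx_1x_2)\le I(A'x_1:C'x_2|B)\le I(A:C|B)_\omega\le\varepsilon .
\]
The first inequality is the chain rule with strong subadditivity. The second holds because the measurements are channels on $A$ and on $C$. \qed

\appendix
\section{A lower bound from the XX chain}

We prove Proposition \ref{prop:sharp}. The Gibbs state is a product over $|\Lambda'|$ chains and $I(A:C|B)$ is additive, so it suffices to treat one chain of $L=6n$ sites. If $R$ purifies its Gibbs state, then
\begin{equation}\label{eq:low}
I(A:C|B)=I(A:CR)-I(A:R)\ge I(A:C)-2S(ABC),
\end{equation}
where $I(A:C)=S(A)+S(C)-S(AC)$.

The Jordan--Wigner transformation turns the Hamiltonian into $-\sum_j(c_j^*c_{j+1}+c_{j+1}^*c_j)$. Its modes are $\sqrt{2/(L+1)}\,\sin\frac{\pi kj}{L+1}$, $k=1,\dots,L$, with energies
\[
\epsilon_k=-2\cos\frac{\pi k}{L+1},\qquad
|\epsilon_k|\ge\frac{4}{L+1}\Bigl|k-\frac{L+1}{2}\Bigr| .
\]
Since $L$ is even, $k-\frac{L+1}2$ is a half-integer. As $\beta/L\to\infty$, the entropy $S(ABC)$ therefore tends to zero. Also the one-particle density matrix $\Pi^\beta$ tends in norm to the projection $\Pi$ on the modes $k\le L/2$. Both limits are uniform in $L$.

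Summing over these modes gives, for $j$ odd and $i>j$ even,
\[
\Pi_{ij}=\frac{\sin\frac{\pi(i-j)}2}{2(L+1)}
\Biggl[\frac1{\sin\frac{\pi(i-j)}{2(L+1)}}+\frac1{\sin\frac{\pi(i+j)}{2(L+1)}}\Biggr].
\]
The bracket is at least $2$, and $\sin\frac{\pi(i-j)}2=-\cos\frac{\pi i}2\,\sin\frac{\pi j}2$. Define unit vectors $f$ and $g$ by $f_j=n^{-1/2}\sin\frac{\pi j}2$ on $A$ and $g_i=n^{-1/2}\cos\frac{\pi i}2$ on $C$, and zero elsewhere. Then $|\langle g,\Pi f\rangle|\ge n/(L+1)\ge\frac17$, and so $|\langle g,\Pi^\beta f\rangle|\ge\frac18$ when $\beta/L$ is large.

The occupation numbers of the modes $f$ and $g$ are projections. They lie in the spin algebras $\caA_A$ and $\caA_C$, because they are even and $A$ and $C$ are intervals. By Wick's theorem their covariance is $-|\langle g,\Pi^\beta f\rangle|^2$. Pinsker's inequality then gives $I(A:C)\ge\frac12\,8^{-4}$. For $\beta\ge bn$ with $b$ large enough, \eqref{eq:low} yields $I(A:C|B)\ge\frac14\,8^{-4}$. \qed

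\end{document}
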